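\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{thmtools}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\usepackage[noabbrev,nameinlink,capitalize]{cleveref}

\declaretheorem[numberwithin=section]{theorem}
\declaretheorem[numberlike=theorem]{lemma}
\declaretheorem[numberlike=theorem]{proposition}
\declaretheorem[numberlike=theorem]{corollary}
\declaretheorem[numberlike=theorem]{observation}

\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\sep}{\operatorname{sep}}
\newcommand{\dem}{\operatorname{dem}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\Explore}{\mathsf{Explore}}
\newcommand{\dt}{\,\mathrm{d}t}

\title{Breaking the Factor 2 for Metric Steiner Forest\\ in Sublinear Time}
\author{Claude}
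\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the problem of estimating the cost of an optimal Steiner forest in
an $n$-point metric that is accessed through distance queries. The best
approximation ratio in the literature for sublinear time is $O(\log n)$, and
Mahabadi and Tarnawski (2026) asked whether a constant is possible.

We show that even a ratio below $2$ is possible. There are absolute constants
$\eta,\delta>0$ and a randomized algorithm that, after reading the demands,
estimates the cost within a factor $2-\eta$ in $O(n^{2-\delta})$ time.
A ratio below $2$ was first achieved in polynomial time only in 2025, and in
sublinear time it was known only for the special case of Steiner Tree.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A metric on $n$ points is described by $\binom n2$ distances, and a sublinear
algorithm may query only a vanishing fraction of them. Such an algorithm
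cannot output even an approximate minimum spanning tree~\cite{Ind99}, but it
can estimate the weight of one within $1+\eps$ in $\tO(n)$ time~\cite{CS09}.
This gives $(2+\eps)$-estimates for metric Steiner Tree and metric TSP, and
much of the later work in the model has aimed to get below $2$. For Steiner
Tree this was done by Chen, Khanna and Tan~\cite{CKT23}, and the optimal
exponent is now known to be $3/2$~\cite{MRTV26b}. For TSP it was done very
recently by Azarmehr and Behnezhad~\cite{AB26}.

\paragraph{Steiner Forest.}
An instance of metric \emph{Steiner Forest} consists of a metric $(V,d)$ and
$k$ pairs of points, called \emph{demands}. We write $\OPT$ for the least
total length of an edge set that connects the two ends of every demand. The
primal-dual method of~\cite{AKR95,GW95} gives a $2$-approximation. That ratio
stood for three decades, until Ahmadi, Gholami, Hajiaghayi, Jabbarzade and
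Mahdavi~\cite{AGHJM25} obtained about $2-10^{-11}$ and Gupta and
Traub~\cite{GT25} obtained $1.994$.

\paragraph{Sublinear Steiner Forest.}
Much less is known in sublinear time, because no single spanning tree
approximates $\OPT$. Mahabadi, Roghani, Tarnawski and Vakilian~\cite{MRTV26a}
gave an $O(\log k)$-estimate in $\tO(n^{3/2})$ time. Mahabadi and
Tarnawski~\cite{MT26} reduced the time to $\tO(k)$. Both algorithms treat the
distance scales separately and lose a factor equal to the number of scales.
The first open question of~\cite{MT26} is whether a better ratio, such as
$O(1)$, can be achieved in sublinear time.

\paragraph{Our contribution.}
We answer this question with a ratio below $2$.

\begin{theorem}[Steiner Forest below $2$]
\label{thm:main}
There are absolute constants $\eta,\delta>0$ and a randomized algorithm that,
given $k$ demands and query access to an $n$-point metric, runs in
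$O(n^{2-\delta}+k)$ time and outputs a number $Z$ such that, with high
probability,
\[
  \OPT\;\le\;Z\;\le\;(2-\eta)\,\OPT .
\]
It makes $O(n^{2-\delta})$ distance queries.
\end{theorem}

Lower bounds for Steiner Tree limit how far the theorem can be improved. A
ratio of $5/3-\eps$ requires $\Omega(n^2)$ queries~\cite{CKT23}. Every fixed
ratio below $2$ requires $\Omega(n^{3/2-\eps})$ queries for every
$\eps>0$~\cite{MRTV26b}, so the near-linear time of~\cite{MT26} cannot be
kept. Our constants $\eta$ and $\delta$ are extremely small, and we have not
tried to optimize them.

\paragraph{Related work.}
The algorithms of~\cite{AGHJM25,GT25} read the whole instance and choose their
improvements globally, so we cannot use them as black boxes. We do use their
central ideas, namely extended moat growing and autarkic
pairs~\cite{AGHJM25}, in the formulation of~\cite{GT25}. In particular,
\cref{lem:lift,lem:autarkic} are variants of lemmas in~\cite{GT25}, and our
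faithful terminals play the role of the actively connected sets of those
papers. Improving a tree by three-terminal stars is due to
Zelikovsky~\cite{Zel93}, and stars were brought to the sublinear setting
in~\cite{CKT23}. We count components by sampling as in~\cite{CRT05,CS09}, and
we bound searches by random hitting sets as in~\cite{TZ05}. The TSP algorithm
of~\cite{AB26} also picks one of constantly many polynomially separated
scales, reads sparse regions completely and contracts crowded ones, as we do in
\cref{sec:sharing}.

The new ingredients are a local simulation of moat growing
(\cref{lem:local}), a bound below $2$ whose terms can all be evaluated
locally (\cref{prop:core}), and a way to measure the length that long demands
share with short ones (\cref{lem:sharing}).

\section{Technical Overview}
\label{sec:overview}

\subsection{Simulating moat growing locally}
The primal-dual algorithm grows \emph{moats} around the terminals. If $Y$ is
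the total growth, then $Y\le\OPT\le2Y$. We would like to estimate $Y$ by
sampling a point and following its moat. The difficulty is that a moat depends
on the earlier growth of its neighbors, and this recursion passes through all
smaller scales.

We avoid the recursion by a pessimistic simulation. We keep a set $Z$ of
explored points and pretend that every point outside $Z$ grows forever. If
none of them reaches our moat, then the simulation of our moat is exact.
Otherwise we add the outside point that reaches it first to $Z$. We also make
a small random set of \emph{hubs} keep growing in the true process. When the
outside point is a hub, the pessimistic simulation was correct and we can
stop. This handles the growth up to a time $T\approx R\cdot\OPT/n$ by reading
$(R\log n)^{O(1)}$ rows of the distance matrix, and we take $R$ to be a small
power of $n$.

\subsection{Local certificates for a ratio below 2}
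The estimate $2Y$ is too large only if $\OPT\approx Y$. We show that in this
case a constant fraction of an optimal forest consists of nearly balanced
trees, along which the moats merge. If much of their length lies below the
roots, then there are many three-terminal stars that are cheaper than the
growth they save. Each star involves only a constant range of scales, and
\emph{any} maximal conflict-free family of stars gives a saving. We can
therefore estimate the saving with the random-greedy independent set oracle.

Otherwise many of the trees are essentially single paths. We recognize their
demands from the histories of two moats, buy these demands directly, and
simulate moat growing a second time on what remains.

\subsection{Long demands}
After rounding to a net, the demands longer than $2T$ have only $\tO(n/R)$
distinct ends. We can read all their rows and evaluate the same bound exactly.
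But adding the two estimates may double the ratio, since a long path can run
through the trees that serve short demands.

To correct for this, we subtract the growth of small moats from the lengths of
long paths. Where a long path passes few points, there is little to subtract.
Where it passes a moderate number, we can read the region completely. Very
crowded regions are rare enough to be contracted. If the total amount
subtracted is large, then the optimum crosses many moats twice, which again
gives a ratio below $2$.

\section{Moat Growing and Its Local Simulation}
\label{sec:moats}

We assume unit-cost arithmetic, and that $n$ exceeds a large constant. ``With
high probability'' means with probability $1-n^{-c}$ for a constant $c$ as
large as we wish. Ends of demands are \emph{terminals}. The \emph{row} of a
point $u$ is the list of distances from $u$, and $B(u,\rho)$ is the closed
ball of radius $\rho$. Functions on edges extend to edge sets by summation.

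We discard demands of length zero and assume that some demand remains. We
replace the demands by a spanning forest of the graph they form, in $O(n+k)$
time. By \cite[Theorem~1.3]{MT26}, in $\tO(n)$ time we obtain a number
$\sigma$ such that, with high probability,
\[
  \sigma\le\OPT\le O(\log n)\cdot\sigma .
\]
We condition on this event. Finally, we duplicate points so that each is an
end of at most one demand. This at most triples $n$ and makes $d$ a
pseudometric. The one-demand property is used only in \cref{sec:fine}.

\subsection{The process}
\label{sec:process}

The process is defined for any symmetric nonnegative lengths $d$, with or
without the triangle inequality. Its parameters are a \emph{rate} $\beta\ge0$
and a \emph{lifetime} $\kappa_u\ge0$ for each point. Points of positive
lifetime are \emph{hubs}, and $\|\kappa\|=\sum_u\kappa_u$.

Each point $u$ has a radius $r_u(t)$, with $r_u(0)=0$. An edge $uv$ is
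\emph{tight} at time $t$ if $r_u(t)+r_v(t)\ge d(u,v)$. The \emph{moats} are the
components of the graph of tight edges, and $S_t(u)$ is the moat of $u$. Each
moat has a budget, initially $0$, and budgets are added when moats merge. Let
$\sep(S)$ be the set of demands with exactly one end in $S$. At time $t$, a
moat $S$ has the first status in the following list that applies to it:
\begin{itemize}[nosep]
  \item \emph{pinned}, if $\kappa_u>t$ for some $u\in S$;
  \item \emph{working}, if $\sep(S)\ne\varnothing$, in which case its budget
        grows at rate $\beta$;
  \item \emph{coasting}, if its budget is positive, in which case its budget
        falls at rate $1$;
  \item \emph{inactive}.
\end{itemize}
Moats of the first three kinds are \emph{active}, and the radii of their
points grow at rate $1$. Without hubs this is the extended moat growing
of~\cite{AGHJM25,GT25}, and if also $\beta=0$ it is the classical process.

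Let $Y(T)$ and $W(T)$ be the integrals over $[0,T)$ of the numbers of active
and working moats, respectively. Coasting is paid for by earlier work, so
\begin{equation}
  \label{eq:YW}
  Y(T)\le(1+\beta)W(T)+\|\kappa\| .
\end{equation}
For an edge $e=uv$, the \emph{load} $\lambda_t(e)$ is the integral over $[0,t)$
of the number of active moats that $e$ leaves. Its \emph{residual length} is
$\ell_t(e)=\max\{0,d(e)-r_u(t)-r_v(t)\}$. The load equals $r_u+r_v$ until $u$
and $v$ share a moat, and is constant afterwards. Hence
\begin{equation}
  \label{eq:load}
  \lambda_t(e)+\ell_t(e)\le d(e).
\end{equation}
Every solution has an edge leaving each working moat, so $W(T)\le\OPT$. Note
also that if the ends of a demand are in different moats at time $t$, then both
have radius $t$, and so the demand is longer than $2t$.

\subsection{From moats to forests}

The next lemma is the usual primal-dual upper bound. We allow some edges to be
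bought in advance and the process to be stopped early.

\begin{lemma}[upper bound]
\label{lem:lift}
Let $E_0,E_1$ be edge sets, and suppose that $E_1$ together with the edges
tight at time $T$ connects every demand. Call the components formed by $E_0$
and the edges tight at time $t$ \emph{groups}, and let $\nu(t)$ be the number
of groups that contain an active moat. Then
\[
  \OPT\le d(E_0)+2\int_0^T\nu(t)\dt+\ell_T(E_1).
\]
In particular, $\OPT\le2Y(T)+\ell_T(E_1)$.
\end{lemma}
\begin{proof}
Start with $E_0$. Scan the edges tight at time $T$ in the order in which they
became tight, and then scan $E_1$. Keep an edge if it joins two different
components. Let $F$ be a minimal set of kept edges such that $E_0\cup F$ is
feasible.

Fix $t<T$. The edges of $F$ between different groups form a forest on the
groups. Suppose exactly one edge of $F$ leaves a group. By minimality, the
path of some demand uses this edge, so exactly one end of that demand lies in
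the group. The moat of that end is active. Thus all leaves of the forest are
among the $\nu(t)$ counted groups, and the degrees of these groups sum to at
most $2\nu(t)$.

If $uv\in F$ became tight at time $t'$, its ends lie in different groups before
$t'$, and $d(u,v)=r_u(t')+r_v(t')$. If $uv\in F$ was kept from $E_1$, its ends
lie in different groups until $T$, and $d(u,v)=r_u(T)+r_v(T)+\ell_T(uv)$. A
radius grows only inside an active moat. Integrating the degree bound therefore
gives $d(F)\le2\int_0^T\nu(t)\dt+\ell_T(E_1)$.
\end{proof}

Given a \emph{horizon} $T$, call a demand \emph{long} if it is longer than
$2T$. Let $N_T$ be a maximal set of ends of long demands with pairwise
distances above $T/\log n$, chosen greedily. Map each end $a$ of a long demand
to a point $c(a)\in N_T$ within distance $T/\log n$. The \emph{coarse
instance} has the same metric and a demand $(c(a),c(\bar a))$ for each long
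demand $(a,\bar a)$. Its optimum is denoted by $\OPT_T$.

\begin{observation}
\label{obs:coarse}
In any process whose lengths are at most $d$, every solution of the coarse
instance can serve as $E_1$ in \cref{lem:lift}.
\end{observation}
\begin{proof}
A demand $(a,\bar a)$ that is not inside a moat at time $T$ is long, and its
ends have radius $T$. So the edges $a\,c(a)$ and $\bar a\,c(\bar a)$ are tight.
\end{proof}

\subsection{The local oracle}

\begin{lemma}[local simulation]
\label{lem:local}
Fix the lengths, rate, lifetimes and horizon $T$. Put each point into $U$
independently with probability $p$, and raise the lifetimes in $U$ to at least
$T$. Let $L=\Theta(p^{-1}\log n)$, with a large constant. With high
probability the following holds for every point $u$.

Let $\tau$ be the first time at which the moat of $u$ meets $U$, capped at
$T$. Then $|S_t(u)|\le L$ for $t<\tau$. A procedure $\Explore(u)$ reads at
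most $L$ rows, takes $nL^{O(1)}$ time, and returns $\tau$, the moat $S_t(u)$
and its status for all $t<\tau$, and $r_u(t)$ for all $t\le T$. If the lengths
obey the triangle inequality, it can be run on any superset of $B(u,2LT)$ in
place of $V$.
\end{lemma}
\begin{proof}
For $Z\subseteq V$, the \emph{$Z$-process} is the process in which all points
outside $Z$ have infinite lifetime. A moat of the $Z$-process, and each of its
points, is \emph{burnt} if the moat contains a point outside $Z$. We handle
simultaneously tight edges one at a time, in a fixed order. A point outside
$Z$ is its own \emph{source}. When a moat is burnt through an edge to a burnt
point $v$, its points take the source of $v$. We claim:
\begin{enumerate}[label=(\alph*),nosep]
  \item Every radius in the $Z$-process is at least the true radius. Every
  unburnt moat is a true moat, with the same radii and budget.
  \item Suppose $x$ is burnt at time $t<T$ and has source $w\in U$. Then $x$
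  is in the true moat of $w$ at time $t$, and its radius is the same in both
  processes until $T$.
\end{enumerate}
We prove (a) by induction over the events of the two processes. Between
events, an unburnt moat has the same status in both, and burnt points grow at
the maximum rate. At an event, every truly tight edge is tight in the
$Z$-process. The converse holds for edges whose ends were unburnt until then.
So a moat that remains unburnt is connected by truly tight edges and is left
by none.

We prove (b) by induction on the order of burning. It holds for $w$ itself.
Suppose a moat $S$ is burnt at time $t$ through an edge to a point $v$ of source
$w$. The radii in $S$ are correct up to time $t$ by (a), and the radius of $v$
is correct by induction. So $S$ joins the moat of $w$ in the true process too.
From then until $T$ it is pinned in both processes.

We now define $\Explore(u)$. If $u\in U$, the answer is immediate. Otherwise
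set $Z=\{u\}$ and repeat the following step.
\begin{quote}
Run the $Z$-process. If $u$ is not burnt before time $T$, stop. Otherwise let
$w$ be its source. If $w\in U$, stop, and if not, add $w$ to $Z$.
\end{quote}
The set $Z$ never meets $U$. Hence, by (a) and (b), the last run gives $\tau$
and all the required data, and $S_t(u)\subseteq Z$ for $t<\tau$.

The points examined, starting with $u$, form a prefix of the sequence that
would be examined if $U$ were empty. That sequence does not depend on $U$. If
it has $L$ or more points, the first $L$ avoid $U$ with probability at most
$e^{-pL}$. A union bound over $u$ gives $|Z|\le L$.

Burnt points grow whatever happens outside $Z$. So a run needs only the
lengths within $Z$ and the shortest edge from each point of $Z$ to
$V\setminus Z$. This gives the bounds on rows and time. Finally, only edges
shorter than $2T$ become tight before $T$, and each new point is joined to $Z$
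by such an edge. This proves the last statement.
\end{proof}

We will take $T=R\sigma/n$ and $p=1/(R\log^3n)$, where $1\le R\le n^{1/10}$.
Then $L=\tO(R)$, and $|U|T=O(\sigma/\log^3n)$ with high probability. By
Hoeffding's inequality, any sum $\sum_{u\in V}\varphi(u)$ with terms in
$[0,3T]$ can be estimated within $\pm\sigma/\log^2n$, with high probability,
from $R^2\log^6n$ uniformly sampled terms. We call this \emph{sampling the sum}.

\begin{corollary}
\label{cor:Y}
With these parameters, $Y(T)$ can be estimated within $\pm o(\OPT)$ by
$\tO(R^2)$ calls to $\Explore$.
\end{corollary}
\begin{proof}
Moats that meet $U$ contribute at most $|U|T$. The others contribute
$\sum_u\varphi(u)$, where $\varphi(u)$ is the integral of $1/|S_t(u)|$ over the
times $t<\tau$ at which $S_t(u)$ is active. Sample this sum.
\end{proof}

\section{A Local Bound Below 2}
\label{sec:core}

Fix the constants
\[
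  C=10^5,\qquad \gamma=\frac1{100C},\qquad
  g=\big\lceil\log_{1+\gamma}(32C)\big\rceil,\qquad
  \beta=\frac{10^{-6}}{20g^2}.
\]
Note that $g\ge1/\gamma$. This section is deterministic and holds for any
$\sigma>0$. We fix a horizon $T$ and run the process on a pseudometric $d$
with rate $\beta$ and an arbitrary set of hubs, each of lifetime $T$. We define
two improvements to the bound $2Y(T)$, and then show that one of them suffices.

\subsection{Claws}

A \emph{checkpoint} is a power of $1+\gamma$ in $[\sigma/n^2,T)$. A
\emph{type} is a pair $(h_1,h_2)$ of checkpoints with $h_1\le h_2\le2Ch_1$. A
terminal $u$ is \emph{$h$-free} if $r_u(h)=h$ and $S_h(u)$ contains no hub. A
\emph{claw} of type $(h_1,h_2)$ is a pair of terminals $(x,y)$ for which there
are a \emph{center} $z\in V$ and an \emph{anchor} $w\in V$ such that
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
  \item $x$ is $h_1$-free, $y$ is $h_2$-free, and $r_w(h_2)=h_2$;
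  \item $y,w\notin S_{h_1}(x)$ and $w\notin S_{h_2}(y)$;
  \item $d(z,x)\le2h_1$, $d(z,y)\le2h_2$, and
        $d(z,x)+d(z,y)+d(z,w)\le2h_2+\frac32h_1$.
\end{enumerate}
The claw \emph{owns} $S_{h_1}(x)$ and $S_{h_1}(y)$ at time $h_1$, and
$S_{h_2}(y)$ at time $h_2$. Two claws of the same type \emph{conflict} if they
own the same moat at the same time. For each type, let $\mathcal M(h_1,h_2)$ be
any maximal conflict-free family of claws, and put
\[
  G=\frac1{20g^2}\sum_{(h_1,h_2)}h_1\,|\mathcal M(h_1,h_2)| .
\]

\begin{lemma}[claws give a saving]
\label{lem:claws}
$\OPT\le2Y(T)-G+\OPT_T$.
\end{lemma}
\begin{proof}
Fix a type, and a center and an anchor for each claw of
$\mathcal M=\mathcal M(h_1,h_2)$. Draw an arc from one claw to another if the
anchor of the first lies in a moat owned by the second. There are no loops,
and out-degrees are at most $2$, so the underlying graph is $5$-colorable. Let
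$\mathcal M'$ be a largest color class. For each claw of $\mathcal M'$, put the
edges $zx,zy,zw$ into $E_0$.

At a time $t<h_1$, the $2|\mathcal M'|$ moats $S_t(x),S_t(y)$ are distinct and
active, and they contain no anchor of $\mathcal M'$. Each is joined by $E_0$ to
the active moat of an anchor. So $\nu(t)$ is at most the number of active moats
minus $2|\mathcal M'|$. For $h_1\le t<h_2$, the moats $S_t(y)$ give a reduction
of $|\mathcal M'|$ in the same way. Counting only the \emph{window}
$[h_1/16,h_2)$, each claw improves the bound of \cref{lem:lift} by at least
\[
  2\big(2\cdot\tfrac{15}{16}h_1+h_2-h_1\big)-\big(2h_2+\tfrac32h_1\big)
  =\tfrac14h_1 .
\]
The type therefore saves at least $h_1|\mathcal M|/20$.

Split the types into $g^2$ classes by the exponents of $h_1$ and $h_2$ modulo
$g$. Since $(1+\gamma)^g\ge32C$, the types of one class have disjoint windows.
Adding edges to $E_0$ never increases $\nu(t)$, so the savings within a class
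add up. The best class saves at least $G$. Now apply
\cref{lem:lift,obs:coarse}.
\end{proof}

\subsection{Autarkic demands}

Fix an order of the demands. A demand $(a,\bar a)$ is \emph{autarkic} if it is
the first member of a set $D$ of demands with the following property: the
times $t<T$ at which $S_t(a)$ and $S_t(\bar a)$ are both working and
\[
  \sep(S_t(a))=\sep(S_t(\bar a))=D
\]
have measure at least $0.4\,d(a,\bar a)$. We call $D$ its \emph{bundle}. Let
$X$ be the set of autarkic demands, viewed as edges. Let $d_X$ be $d$ with the
lengths of these edges set to $0$, and let $\OPT(d_X)$ be the optimum for these
lengths.

For the analysis, fix an inclusion-minimal optimal forest $F^\star$. For
$e\in F^\star$, let $\dem(e)\ne\varnothing$ be the set of demands whose path in
$F^\star$ uses $e$. The \emph{degree} of a moat is the number of edges of
$F^\star$ leaving it. If $e$ is the only such edge, then $\sep(S)=\dem(e)$. In
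particular, a coasting moat never has degree $1$.

We measure sets of pairs (moat, time) by integrating over time. Call a pair
\emph{perfect} if the time is below $T$ and the moat is working and has degree
$1$. Its \emph{edge} is the edge of $F^\star$ that leaves it. Let $P$ be the
measure of the perfect pairs. Let $\zeta$ be the measure of the coasting pairs
of positive degree over the entire run, including times after $T$. Put
$\xi=\OPT-W(T)$. Summing \eqref{eq:load} over $F^\star$ gives
$\OPT\ge P+2(W(T)-P)+2\zeta$. Therefore
\begin{equation}
  \label{eq:excess}
  W(T)-P\le\xi,\qquad \OPT-P\le2\xi,\qquad \zeta\le\xi/2 .
\end{equation}

\begin{lemma}[autarkic demands lower the optimum]
\label{lem:autarkic}
$\OPT(d_X)\le\OPT-0.8\,d(X)+\xi$.
\end{lemma}
\begin{proof}
We first show that distinct bundles are disjoint. Let $(a,\bar a)$ have bundle
$D$, and let $\tau\le d(a,\bar a)/2$ be the time at which its ends join one
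moat. At each time counted in the definition, every demand of $D$ has one end
in $S_t(a)$ and the other in $S_t(\bar a)$. So the ends of every demand of $D$
join at the same time $\tau$, and the counted times fill at least $0.8$ of
$[0,\tau)$. If bundles $D$ and $D'$ share a demand with an end $s$, they thus
share a counted time $t$, and $D=\sep(S_t(s))=D'$.

For each bundle $D$, delete from $F^\star$ the set $E_D=\{e:\dem(e)=D\}$. Then
add $X$. A demand outside all bundles keeps its path. The path of a demand
$(s,\bar s)\in D$ contains all of $E_D$ and no other deleted edge, and so does
the path of $(a,\bar a)$. Two paths in a forest intersect in a subpath. Hence,
if $E_D\ne\varnothing$, one of $s,\bar s$ is still connected to $a$ and the
other to $\bar a$. The new edge set is therefore feasible.

The working pairs before time $T$ whose set $\sep(S)$ is a bundle have measure
at least $0.8\,d(X)$. By \eqref{eq:excess}, all but a measure $\xi$ of them are
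perfect. Each of these perfect pairs loads a deleted edge, so the deleted
length is at least $0.8\,d(X)-\xi$.
\end{proof}

Let $Y'(T)$ be the total growth until $T$ of the process with lengths $d_X$,
rate $0$ and arbitrary lifetimes $\kappa'$. The main result of this section is
the following.

\begin{proposition}
\label{prop:core}
The number $A=\min\{2Y(T)-G,\ d(X)+2Y'(T)\}$ satisfies
\[
  \OPT-\OPT_T\;\le\;A\;\le\;(2-\beta)\OPT+2\|\kappa\|+2\|\kappa'\|+2\sigma/n .
\]
\end{proposition}

\subsection{The shape of a nearly tight optimum}

Call a terminal \emph{faithful} if, throughout the entire run, its moat is
active whenever it does not contain the terminal's whole component of
$F^\star$. A demand's two ends are active until they share a moat, so both are
faithful or neither is. For each component $K$ of $F^\star$ that has faithful
terminals, let $V_K$ be the set of these terminals and let $K'$ be the subtree
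of $K$ that they span. Sums over $K$ range over these components. We will use
the following fact:
\begin{equation}
  \label{eq:merge}
  a,b\in V_K\ \text{ and }\ d(a,b)\le2t\quad\Longrightarrow\quad S_t(a)=S_t(b).
\end{equation}
Indeed, otherwise neither moat has contained $K$, so both radii equal $t$ and
$ab$ is tight.

Let $P_K(t)$ be the number of perfect moats at time $t$ whose edge lies in
$K'$. We say that these moats \emph{belong to $K$}. Such a moat $S$ contains
one side of its edge in $K$ and avoids the other. So it contains some but not
all of $V_K$. Moreover, every demand of $\sep(S)$ has its ends in $V_K$. To see
this, note that the demand lies in $K$, that its end in $S$ has been active so
far, and that from now on this end shares a moat with a terminal of $V_K$. Put
\[
  \Delta_K=d(K')-\int_0^\infty P_K(t)\dt\;\ge\;0 .
\]

\begin{lemma}[the faithful part]
\label{lem:faithful}
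If $\xi\le\frac32\beta\,\OPT$, then $\sum_Kd(K')\ge\OPT/5$ and
$\sum_K\Delta_K\le3\beta\,\OPT$.
\end{lemma}
\begin{proof}
Each edge of $F^\star$ is at least as long as the load it receives from perfect
pairs. So $\sum_K\Delta_K\le\OPT-P\le2\xi$, which is the second claim.

Let $W_0$ be the measure of the working pairs $(S,t)$ with $t<T$ that separate
no demand with faithful ends. For such a pair, take a demand of $\sep(S)$ and
its end $a\in S$. Since $a$ is not faithful, at some later time it lies in an
inactive moat that does not contain its component of $F^\star$. That moat has
budget $0$. Viewing budget as a fluid, we see that the budget earned by $(S,t)$
has been spent by coasting moats that contain $a$ but not its whole component.
These moats have positive degree. Hence $\beta W_0\le\zeta\le\xi/2$, and so
$W_0\le\frac34\OPT$.

A perfect moat that separates a demand with faithful ends belongs to some $K$.
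Thus $\sum_Kd(K')\ge P-W_0\ge(\frac14-3\beta)\OPT\ge\OPT/5$.
\end{proof}

\paragraph{Rooting the trees.}
View $K'$ as a continuous tree. Root it at a point whose tree distance $H_K$ to
the nearest terminal of $V_K$ is as large as possible. Demands have positive
length, so $H_K>0$. The balls of radius $H_K$ around $V_K$ cover $K'$. By
\eqref{eq:merge}, all of $V_K$ is in one moat at time $H_K$, and so $P_K(t)=0$
for $t\ge H_K$.

By adding edges of length zero and suppressing non-root nodes of degree two,
make $K'$ a full binary tree with leaf set $V_K$. Every node other than the root
is located at a point of $V$. For an internal node $z$, take the leaf nearest to
$z$ in each of its two branches, breaking ties by a fixed order. Call the nearer
of the two $b(z)$ and the other $a(z)$. Let $m(z)\le f(z)$ be their tree
distances from $z$, and put $\mu(z)=(m(z)+f(z))/2$. At the root, $m=f=H_K$,
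since otherwise moving the root into the deeper branch would increase $H_K$. The
paths from $a(z)$ to $z$, together with the path from $b(\mathrm{root})$ to the
root, partition the edges. Hence
\begin{equation}
  \label{eq:tree}
  d(K')=H_K+\sum_zf(z)=2H_K+Q_K,
  \qquad\text{where } Q_K=\sum_{z\ne\mathrm{root}}f(z).
\end{equation}

\paragraph{Clusters.}
The arcs $a(z)\to b(z)$ form a spanning tree of $V_K$, directed towards
$b(\mathrm{root})$. Call $z$ \emph{open} at time $t$ if $\mu(z)>t$, and let
$n_K(t)$ be the number of open nodes. Removing their arcs splits $V_K$ into
$n_K(t)+1$ \emph{clusters}. By \eqref{eq:merge}, each cluster lies inside a
moat. If $z$ is open, then $a(z)$ is the unique sink of its cluster. This
cluster lies in the branch of $z$ that contains $a(z)$, because the arc of $z$
is the only arc with exactly one end in that branch.

Every moat that belongs to $K$ contains a cluster. So
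$\df_K(t)=n_K(t)+\mathbf 1[t<H_K]-P_K(t)$ is a nonnegative integer, and
\eqref{eq:tree} gives
\begin{equation}
  \label{eq:deficit}
  \Delta_K=\sum_z\big(f(z)-\mu(z)\big)+\int_0^\infty\df_K(t)\dt .
\end{equation}
An open node $z$ is \emph{clean} at time $t$ if $S_t(a(z))$ belongs to $K$ and
contains only one cluster of $V_K$. At most $2\df_K(t)$ open nodes are not
clean. This is clear for $t\ge H_K$. For $t<H_K$, at least
$2P_K(t)-(n_K(t)+1)$ of the moats that belong to $K$ contain a single cluster,
which leaves at most $2\df_K(t)$ other clusters.

An internal node $z$ is \emph{good} if $\mu(z)\ge2\sigma/n^2$,
$f(z)\le(1+\gamma)\mu(z)$, and $z$ is clean at some time
$t_z\in[(1-\gamma)\mu(z),\mu(z))$. Otherwise it is \emph{bad}. By
\eqref{eq:deficit}, the nodes of $K'$ that violate the second or third condition
have total $\mu$-value at most $2\Delta_K/\gamma$, and thus total $f$-value at
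most $3\Delta_K/\gamma$. There are at most $n$ internal nodes in all. So
\begin{equation}
  \label{eq:bad}
  \sum_{z\text{ bad}}f(z)\le\frac3\gamma\sum_K\Delta_K+\frac{4\sigma}n .
\end{equation}
For a good node $z$, let $h(z)$ be the largest power of $1+\gamma$ that is at
most $(1-\gamma)\mu(z)$. Then
\[
  (1-2\gamma)\mu(z)\le h(z)\le(1-\gamma)\mu(z)\le m(z).
\]
Since $h(z)\le t_z<T$, the number $h(z)$ is a checkpoint.

\begin{lemma}[good nodes have private moats]
\label{lem:private}
If $z$ is good and $h\le h(z)$, then $a(z)$ is $h$-free. If $z'$ is another good
node, in any tree, and also $h\le h(z')$, then $S_h(a(z))\ne S_h(a(z'))$.
\end{lemma}
\begin{proof}
Let $z$ be a node of $K'$. At time $t_z$ the moat $S$ of $a(z)$ is working and
does not contain $K$. As $a(z)$ is faithful, the first claim follows.

For the second, assume $t_z\le t_{z'}$ and suppose $a(z')\in S$. If $z'$ is in
the same tree, then it is open at time $t_z$, so $S$ contains two clusters. This
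contradicts cleanness. If $z'$ comes from another component $K_2$ of $F^\star$,
then no edge of $K_2$ leaves $S$, so $S$ contains $K_2$. Then the moat of
$a(z')$ cannot belong to $K_2$ at time $t_{z'}$, again a contradiction.
\end{proof}

\begin{lemma}[branching gives claws]
\label{lem:many-claws}
Call a non-root internal node $z$ with parent $p$ \emph{useful} if $z$ and $p$
are good and $\mu(p)\le C\mu(z)$. Then
\[
  \sum_{(h_1,h_2)}h_1|\mathcal M(h_1,h_2)|\ge\frac1{18}\sum_{z\text{ useful}}f(z).
\]
\end{lemma}
\begin{proof}
For a useful $z$, put $h_1=\min\{h(z),h(p)\}$ and $h_2=h(p)$. We show that
$(x,y)=(a(z),a(p))$ is a claw of this type, with center $z$ and anchor $w=b(p)$.

Since $(1-\gamma)\mu(z)\le m(z)\le f(p)\le(1+\gamma)\mu(p)$, we have
$h_1\ge(1-4\gamma)\mu(z)$. So $f(z)\le1.1h_1$ and
$h_2\le\mu(p)\le C\mu(z)\le2Ch_1$. Also
\[
  2\mu(p)\le\frac{2h_2}{1-2\gamma}\le2h_2+5\gamma h_2\le2h_2+0.1h_1 .
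\]
One of $y,w$ is $b(z)$, so the tree path between them passes through $z$. It
has length $2\mu(p)$. The three distances from $z$ therefore sum to at most
$2h_2+1.2h_1$. Moreover $d(z,y)\le\max\{m(z),2\mu(p)-m(z)\}\le2h_2$, because
$h_1\le m(z)\le1.1h_1$. This proves (iii).

Neither $y$ nor $w$ is in the branch of $z$ that contains $x$, and $w$ is not in
the branch of $p$ that contains $y$. So (ii) follows from cleanness at times
$t_z$ and $t_p$. In particular, the moat of $w$ does not contain $K$ at time
$h_2$, so $r_w(h_2)=h_2$. The rest of (i) is \cref{lem:private}.

The trees have maximum degree $3$, so the pairs $\{z,p\}$ split into three
matchings. By \cref{lem:private}, claws of one type that come from one matching
are distinct and do not conflict. A claw owns at most three moats, so a maximal
conflict-free family is at least a third as large as any conflict-free family.
Taking the best matching and using $h_1\ge f(z)/2$ gives the factor
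$\frac13\cdot\frac13\cdot\frac12$.
\end{proof}

\begin{lemma}[paths give autarkic demands]
\label{lem:dumbbell}
Call $K$ a \emph{dumbbell} if $Q_K\le H_K/100$ and $\Delta_K\le H_K/100$. Then
$d(X)\ge0.9\sum_{K\text{ dumbbell}}d(K')$.
\end{lemma}
\begin{proof}
Let $K$ be a dumbbell and $H=H_K$. For $t\in[H/100,H)$ only the root is open.
So there are two fixed clusters, and $\df_K(t)=2-P_K(t)$. By
\eqref{eq:deficit}, $P_K(t)=2$ on a set of such times of measure at least
$0.98H$. At these times the two clusters lie in two moats that belong to $K$.
Both moats separate exactly the set $D\ne\varnothing$ of demands with one end in
each cluster.

The first demand of $D$ has length at most $d(K')\le2.01H$, so it is autarkic.
Its ends stay in different moats for time at least $0.98H$, so its length is at
least $1.96H\ge0.9\,d(K')$.
\end{proof}

\begin{proof}[Proof of \cref{prop:core}]
Applying \cref{lem:lift,obs:coarse} to $d_X$ gives
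\[
  \OPT\le d(X)+\OPT(d_X)\le d(X)+2Y'(T)+\OPT_T .
\]
Together with \cref{lem:claws}, this proves the lower bound. For the upper bound
we distinguish three cases.

\emph{Case 1: $\xi>\frac32\beta\,\OPT$.} By \eqref{eq:YW},
\[
  2Y(T)\le2(1+\beta)(1-\tfrac32\beta)\OPT+2\|\kappa\|
  \le(2-\beta)\OPT+2\|\kappa\| .
\]
In the other two cases $\xi\le\frac32\beta\,\OPT$, so \cref{lem:faithful}
applies.

\emph{Case 2: the dumbbells have $\sum d(K')\ge\OPT/10$.} Then
$d(X)\ge0.09\,\OPT$ by \cref{lem:dumbbell}. We have
$Y'(T)\le\OPT(d_X)+\|\kappa'\|$, so \cref{lem:autarkic} gives
\[
  d(X)+2Y'(T)\le2\OPT-0.6\,d(X)+2\xi+2\|\kappa'\|\le1.95\,\OPT+2\|\kappa'\| .
\]

\emph{Case 3: the other components have $\sum d(K')\ge\OPT/10$.} By
\eqref{eq:tree}, each of them has $d(K')\le201Q_K+200\Delta_K$. Hence
$\sum_KQ_K\ge4.9\cdot10^{-4}\,\OPT$.

We bound the part of this sum that comes from nodes that are not useful. Bad
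nodes are covered by \eqref{eq:bad}. A good node $z$ with parent $p$ has
$f(z)\le2m(z)\le2f(p)$, so good children of bad nodes contribute at most four
times the bound in \eqref{eq:bad}. Good nodes with $\mu(z)<\mu(p)/C$ contribute
at most $2(1+\gamma)\sum_p\mu(p)/C\le3\,\OPT/C$. Therefore
\[
  \sum_{z\text{ useful}}f(z)
  \ge\Big(4.9\cdot10^{-4}-\frac{45\beta}\gamma-\frac3C\Big)\OPT-\frac{20\sigma}n
  \ge4\cdot10^{-4}\,\OPT-\frac{20\sigma}n .
\]
By \cref{lem:many-claws}, $G\ge20\beta\,\OPT-2\sigma/n$. Since
$2Y(T)\le(2+2\beta)\OPT+2\|\kappa\|$, the upper bound follows.
\end{proof}

\section{The Sublinear Estimator}
\label{sec:algorithm}

In \cref{sec:fine,sec:long} the horizon is $T=R\sigma/n$, where
$1\le R\le n^{1/10}$. We use the following bound for the oracle of Nguyen and
Onak~\cite{NO08}.

\begin{theorem}[Yoshida, Yamamoto and Ito~\cite{YYI09}]
\label{thm:yyi}
Order the vertices of a graph with $N$ vertices and $M$ edges uniformly at
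random. To decide whether a vertex is in the greedy maximal independent set for
this order, recurse on its earlier neighbors in increasing order, and stop at
the first one that is in the set. The expected number of calls, summed over all
$N$ starting vertices, is $O(N+M)$.
\end{theorem}

\subsection{Small scales by sampling}
\label{sec:fine}

\begin{lemma}
\label{lem:fine}
With high probability we can compute a number $\widehat A$ with
\[
  \OPT-\OPT_T-o(\OPT)\le\widehat A\le(2-\beta)\OPT+o(\OPT).
\]
Conditioned on an event of high probability, the expected time is
$\tO(n^2/R)+n(R\log n)^{O(1)}$.
\end{lemma}
\begin{proof}
We choose hubs with $\|\kappa\|,\|\kappa'\|=o(\OPT)$, and estimate the four
quantities in \cref{prop:core} within $o(\OPT)$. There are $O(\log n)$
checkpoints and types. Let $p=1/(R\log^3n)$, and let $L$ be as in
\cref{lem:local}.

\paragraph{The hubs.}
Sample a set $U'$ at rate $p$ and read its rows. With high probability, the $L$
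points nearest to any given point include a point of $U'$. Call $u$
\emph{$h$-remote} if $B(u,2h)$ misses $U'$. Such a ball has fewer than $L$
points, and we know which points are $h$-remote.

For each checkpoint $h$, sample the $h$-remote points at rate $p/L$. For each
sampled point $u$, read its row and add $B(u,2h)$ to a set $U''$. With high
probability, $|U''|=O(np\log n)$ and, for every checkpoint $h$,
\begin{equation}
  \label{eq:remote}
  \text{every $z\notin U''$ has at most $L^2$ $h$-remote points in $B(z,2h)$.}
\end{equation}
Finally, sample an independent set $U$ at rate $p$ for \cref{lem:local}. The
hubs are $U\cup U'\cup U''$. Then $\|\kappa\|=O(\sigma/\log^2n)$, and the time
so far is $\tO(n^2/R)$.

\paragraph{The quantities $Y(T)$, $d(X)$ and $Y'(T)$.}
\Cref{cor:Y} estimates $Y(T)$. A moat that meets $U$ is not working, so two
calls to $\Explore$ decide whether a demand is autarkic. Autarkic demands have
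length at most $2.5T$, so we can sample the sum $d(X)$. Each point has at most
one demand, so the same test gives a row of $d_X$ in $nL^{O(1)}$ time. We
estimate $Y'(T)$ by applying \cref{cor:Y} to $d_X$, with a fresh sample as the
only hubs.

\paragraph{The quantity $G$.}
Fix a type, and let $(x,y)$ be a claw with center $z$. A hub within distance
$2h$ of a point of radius $h$ is in that point's moat at time $h$. So $x$ is
$h_1$-remote, $y$ is $h_2$-remote, and $z$ is not a hub. Given one of $x,y$,
there are thus fewer than $L$ choices for $z$. By \eqref{eq:remote}, each of
them leaves at most $L^2$ choices for the other terminal. We list these choices
from $O(L)$ rows.

For each choice, the best anchor is the point nearest to $z$ that satisfies (i)
and (ii). If $x$ and $y$ are free, then every hub satisfies the conditions on
$w$, so it suffices to try the $L$ points nearest to $z$. All conditions can be
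checked with $\Explore$. Hence we can list the at most $2L^3$ claws that involve
a given point in $nL^{O(1)}$ time.

Owned moats have at most $L$ points. So the conflict graph has $O(nL^3)$
vertices and maximum degree $O(L^4)$, and a neighborhood can be listed in
$nL^{O(1)}$ time. Let $\mathcal M(h_1,h_2)$ be its greedy maximal independent
set for a random order, whose ranks we generate on demand. Each point is the
first coordinate of at most one claw of $\mathcal M(h_1,h_2)$. By
\cref{thm:yyi}, deciding this for a uniformly random point takes $L^{O(1)}$
calls in expectation. We can therefore sample the sum
$h_1|\mathcal M(h_1,h_2)|$. The errors over all types add up to
$O(\sigma/\log n)$.
\end{proof}

\subsection{Long demands explicitly}
\label{sec:long}

From each point of $N_T$ there starts a path of $F^\star$ that is longer than
$2T$. The initial pieces of length $T/(2\log n)$ of these paths are disjoint.
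Hence
\begin{equation}
  \label{eq:net}
  |N_T|\le\frac{2\,\OPT\log n}T=\tO(n/R).
\end{equation}
We can thus build the coarse instance, and read the rows of $N_T$, in
$\tO(n^2/R)$ time. We keep only a spanning forest of its demands.

A process without hubs on $N$ points with $O(N)$ demands can be run explicitly
in $\tO(N^2)$ time, as in~\cite{GW95}. One keeps the next edge to become tight
between each two moats in a priority queue. There are $O(N)$ events, and each
causes $O(N)$ updates.

\begin{lemma}
\label{lem:long}
In $\tO(n^2/R)$ time we can compute $\widehat B$ with
$\OPT_T\le\widehat B\le(2-\beta)\OPT_T+o(\OPT)$.
\end{lemma}
\begin{proof}
If there is no long demand, put $\widehat B=0$. Otherwise apply
\cref{prop:core} to the coarse instance, with no hubs and with the length of its
longest demand as the horizon. That horizon leaves no long demands. It is at
most $2\,\OPT$, so there are $O(\log n)$ types. We compute $\widehat B=A$
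exactly. Put $N=|N_T|$.

\emph{Non-terminals do not affect the process.} A moat without terminals has
diameter $0$ and radii $0$. Every point $v$ of any other moat shares that moat
with a terminal $u$ such that $r_u\ge r_v+d(u,v)$. This holds by the triangle
inequality when $v$ is absorbed, and afterwards the two radii grow together.
Consequently, when an edge between two moats with terminals is tight, so is an
edge between two of their terminals. The same holds for $d_X$, which differs
from $d$ only between terminals. So we can run both processes on the terminals
alone. Only $O(N)$ terminal sets ever occur as moats, so we obtain $Y$, $X$ and
$Y'$ in $\tO(N^2)$ time. The same invariant shows that an anchor is at distance
$0$ from a terminal, so we may take anchors to be terminals.

\emph{Maximal families.} For each type, go through the centers $z\in V$. While
there is a claw with center $z$ that conflicts with no chosen claw, choose it.
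This makes $n+O(N)$ searches, and we show that each takes $O(N)$ time.

For each of the roles $x,y,w$, list the terminals that meet the conditions on
that role alone. For $x$ and $y$, these include not being in a moat that is
already owned at a time when the claw would own it. Order each list by distance
from $z$. Keep the nearest point in each $h_1$-moat, then the three nearest
survivors in each $h_2$-moat, and then the six nearest survivors overall. Given
the other two roles, condition (ii) forbids at most two $h_1$-moats and one
$h_2$-moat for the third. So each of the three steps preserves an allowed point
that is no farther from $z$. Hence, if a suitable claw exists, one is found among
the $6^3$ remaining triples.
\end{proof}

\subsection{Sharing between long and short demands}
\label{sec:sharing}

Let $J=\lceil32/\beta^2\rceil$, and let $\delta_0>0$ be a constant fixed later.
For $0\le j\le J$ put
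\[
  R_j=n^{3^j\delta_0},\qquad T_j=R_j\sigma/n .
\]
Sample independent sets $U_j$ at rates $1/(R_j\log^3n)$. The lifetime of a point
is the largest $T_j$ for which it lies in $U_j$, or $0$ if there is none. The
\emph{plain process} has these lifetimes, lengths $d$ and rate $0$. From now on,
$Y,W,\lambda$ and $\ell$ refer to this one process. With high probability
$\|\kappa\|=o(\OPT)$, and \cref{lem:local} applies to each pair $(U_j,T_j)$.

Fix $j\ge1$, and write $R=R_{j-1}$, $t=T_{j-1}$ and $T=T_j=R^3\sigma/n$. By
\eqref{eq:net}, $|N_T|=\tO(n/R^3)$.

We compare with the following coarse solution. Starting from $F^\star$, add each
edge $a\,c(a)$ that joins two different components. This gives a forest $F^+$.
At most $\OPT/(2T)$ components of $F^\star$ contain a long demand, and each added
edge has length at most $T/\log n$. So $d(F^+)\le\OPT+o(\OPT)$. Let $F$ be a
minimal subforest of $F^+$ that solves the coarse instance. All its leaves are
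in $N_T$.

\begin{lemma}[sharing lowers the growth]
\label{lem:W}
$W(t)\le\OPT-d(F)+\frac12\lambda_t(F)+o(\OPT)$.
\end{lemma}
\begin{proof}
Every working moat is left by an edge of $F^+$. Consider the working pairs before
time $t$. Those left by an edge of $F^+\setminus F$ have measure at most
$d(F^+)-d(F)$. Those left by at least two edges of $F$ have measure at most
$\lambda_t(F)/2$. A moat left by exactly one edge of $F$ contains a leaf of $F$.
These last pairs have measure at most $|N_T|\,t=o(\OPT)$.
\end{proof}

\begin{lemma}[estimating residual lengths]
\label{lem:sharing}
With high probability, in time $\tO(n^2/R)+nR^{O(1)}$ we can compute
$\widehat C$ with
\[
  \OPT\le2Y(T)+\widehat C+o(\OPT)
  \qquad\text{and}\qquad
  \widehat C\le2\big(d(F)-\lambda_t(F)\big)+o(\OPT).
\]
\end{lemma}
\begin{proof}
Let $L=\tO(R)$ be the bound of \cref{lem:local} for $(U_{j-1},t)$. Put
$\Lambda=Rt\log n$ and $\Lambda'=\Lambda+2Lt=\tO(R^2)\cdot\sigma/n$.

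\paragraph{Construction.}
The \emph{landmarks} are the points of $N_T$ and a fresh sample of $V$ at rate
$\Theta(\log n/R)$. Read their rows. A landmark $x$ is \emph{light} if
$|B(x,\Lambda')|\le R^3$, and \emph{heavy} otherwise. For each light $x$, read
all distances within $B(x,\Lambda')$. By the last statement of \cref{lem:local},
this determines $r_u(t)$ for every $u\in B(x,\Lambda)$, in $R^{O(1)}$ time.
Choose a maximal set of heavy landmarks at pairwise distances above $2\Lambda'$,
and call them \emph{depots}. Their balls of radius $\Lambda'$ are disjoint, so
there are at most $n/R^3$ depots.

Let $\Gamma$ be the complete graph on the landmarks in which the length of $xx'$
is the least of the following values that apply, in either order of $x,x'$:
\begin{enumerate}[label=(\arabic*),nosep]
  \item $d(x,x')$;
  \item the least $\ell_t$-length of a path from $x$ to $x'$ inside
        $B(x,\Lambda)$, if $x$ is light and $x'\in B(x,\Lambda)$;
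  \item $0$, if $x$ is a depot and $d(x,x')\le3\Lambda'$.
\end{enumerate}
Run the classical process on $\Gamma$ with the coarse demands until it ends. Let
$\widehat C$ be twice its total growth. There are $\tO(n/R)$ landmarks, so the
time bound holds.

\paragraph{First inequality.}
By \cref{lem:lift}, $\Gamma$ has a forest of length at most $\widehat C$ that
connects the coarse demands. We may assume that its leaves are in $N_T$. In a
forest, $\sum_v\max\{\deg v-2,0\}$ is at most the number of leaves. So at most
$2n/R^3+|N_T|$ edges of this forest meet a depot. Its edges of kind (3) thus have
total $d$-length at most $\tO(n/R^3)\cdot3\Lambda'=o(\OPT)$. Replace each edge of
kind (2) by its path. We obtain a coarse solution $E_1$ with
$\ell_T(E_1)\le\ell_t(E_1)\le\widehat C+o(\OPT)$. Now apply
\cref{lem:lift,obs:coarse}.

\paragraph{Second inequality.}
Double the edges of $F$ and take an Euler tour of each component. These tours do
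not depend on the sampled landmarks. A subwalk with $\lfloor R\rfloor$ edges
visits $\Omega(R)$ distinct points, so with high probability every such subwalk
has a landmark in its interior. Cut the tours at every visit to a landmark. Each
piece $\pi$ joins two landmarks $x,x'$ and has at most $R$ edges.

If $d(\pi)>\Lambda$, use the direct edge $xx'$. All radii are at most $t$, so its
length is at most
\[
  d(\pi)\le\ell_t(\pi)+2Rt\le\ell_t(\pi)+2d(\pi)/\log n .
\]
If $d(\pi)\le\Lambda$ and $x$ is light, then rule (2) gives length at most
$\ell_t(\pi)$. If $d(\pi)\le\Lambda$ and $x$ is heavy, then rule (3) joins both
$x$ and $x'$ to one depot at no cost.

We obtain closed walks in $\Gamma$ of total length at most
$2\ell_t(F)+o(\OPT)$, and the ends of each coarse demand lie on a common walk.
These walks cross every working moat of the process on $\Gamma$ at least twice.
So $\widehat C\le2\ell_t(F)+o(\OPT)$, and \eqref{eq:load} finishes the proof.
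\end{proof}

\subsection{The algorithm}

\begin{proof}[Proof of \cref{thm:main}]
Put $\eta=\beta^2/100$. For each $j=1,\dots,J$, use the horizon $T_j$ to compute
$\widehat A_j$, $\widehat B_j$ and $\widehat C_j$ by
\cref{lem:fine,lem:long,lem:sharing}. Also compute an estimate $\widehat Y_j$ of
$Y(T_j)$ for the plain process by \cref{cor:Y}. Output
\[
  Z=(1+\eta)\min_{1\le j\le J}\ \min\big\{\widehat A_j+\widehat B_j,\ \
  2\widehat Y_j+\widehat B_j,\ \ 2\widehat Y_j+\widehat C_j\big\}.
\]

\emph{Lower bound.} Each of the three sums is at least $\OPT-o(\OPT)$. For the
first, this follows from \cref{lem:fine,lem:long}. For the second, it follows
from \cref{lem:lift,obs:coarse,lem:long}. For the third, it is
\cref{lem:sharing}. Hence $Z\ge\OPT$.

\emph{Upper bound.} Since $W(T_J)\le\OPT$, some $j$ has
$W(T_j)-W(T_{j-1})\le\OPT/J$. Fix this $j$ and the forest $F$ defined for it.
Write $b=d(F)\ge\OPT_{T_j}$ and $\lambda=\lambda_{T_{j-1}}(F)$. We omit
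$o(\OPT)$ terms.

If $b\le\beta\,\OPT/4$, then
\[
  \widehat A_j+\widehat B_j\le(2-\beta)\OPT+2b\le(2-\beta/2)\OPT .
\]
Now suppose $b>\beta\,\OPT/4$. By \eqref{eq:YW} and \cref{lem:W},
$2\widehat Y_j\le(2+2/J)\OPT-2b+\lambda$. Therefore
\begin{align*}
  2\widehat Y_j+\widehat B_j&\le(2+2/J)\OPT-\beta b+\lambda,\\
  2\widehat Y_j+\widehat C_j&\le(2+2/J)\OPT-\lambda .
\end{align*}
The average of these two bounds is at most
$(2+\beta^2/16-\beta^2/8)\OPT=(2-\beta^2/16)\OPT$. In both cases the minimum is
at most $(2-4\eta)\OPT$ for large $n$, even with the omitted terms. Hence
$Z\le(2-\eta)\OPT$.

\emph{Complexity.} Choose $\delta_0$ so small that $R_J\le n^{1/10}$ and that
every term $n(R_J\log n)^{O(1)}$ above is $O(n^{3/2})$. Conditioned on events of
high probability, the expected time after reading the demands is then
$\tO(n^{2-\delta_0})$. Abort a run, with output $0$, when it exceeds a large
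multiple of this bound. By Markov's inequality, a run gives a correct output with
probability at least $2/3$. The median of $O(\log n)$ runs is correct with high
probability. The theorem follows with $\delta=\delta_0/2$.
\end{proof}

\section{Open questions}
\label{sec:open}

Two gaps remain between \cref{thm:main} and the lower bounds inherited from
Steiner Tree.
\begin{itemize}
  \item Can a ratio below $2$ be achieved with $\tO(n^{3/2})$ queries, matching
  the bound of~\cite{MRTV26b}? Our exponent is so close to $2$ mainly because we
  choose among $J$ scales in \cref{sec:sharing}.
  \item What is the best ratio achievable with $o(n^2)$ queries? It lies between
  $5/3$ and $2-\eta$.
\end{itemize}

\section*{AI Disclosure}
This paper, including its algorithm and proofs, was produced by an AI system. It
has not been independently verified.

\end{document}
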